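\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\qin}{q_{\mathrm{in}}}
\newcommand{\qacc}{q_{\mathrm{acc}}}
\newcommand{\zacc}{z_{\mathrm{acc}}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}

\begin{document}
\title{The Complexity of the Carnot--Carath\'eodory Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the complexity of computing $n$ digits of the Carnot--Carath\'eodory distance of a fixed sub-Riemannian structure with polynomial vector fields. In step at most two, a spectral approximation converges geometrically and gives a polynomial-time algorithm. In step three there is a single structure whose distance is $\PSPACE$-complete. We then show that the distance is $\PSPACE$-complete on every free Carnot group of rank at least two and sufficiently large step. Equivalently, it is $\PSPACE$-complete to find the length of the shortest path with a given truncated signature, even for plane paths and a fixed truncation level. The same holds for word length in a fixed free nilpotent group, when elements are given by binary coordinates.
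\end{abstract}

\maketitle

\section{Introduction}

Many systems can move in only a few directions at each instant, and yet reach every configuration. The least length needed to do so is the \emph{Carnot--Carath\'eodory distance}. It is the optimal cost in nonholonomic motion planning, and it describes nilpotent groups at large scale \cite{Mo}. In rough path theory it is the length of the shortest path with a given truncated signature \cite{FV}. Hence, there is considerable interest in computing it.

Formulas are known for special structures, notably for large classes of groups of step two \cite{Li}. Otherwise one relies on numerical methods. Grid methods such as \cite{Mi} search globally, at a cost that grows like a power of $1/\varepsilon$ for accuracy $\varepsilon$. Optimization over paths, as used for signatures in \cite{PSS,RSP}, does not come with a bound on the cost of finding the global minimum. In contrast, $n$ digits of the solution of a fixed polynomial differential equation at a fixed time can be computed in time polynomial in $n$ \cite{MM}. Sub-Riemannian structures of interest are usually polynomial, so it is natural to ask whether their distance can be computed equally fast. This question is not a named conjecture, but we know of neither a general algorithm of this kind nor a hardness result for any fixed analytic structure.

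In this paper, we answer the question and locate the step at which the answer changes. The distance is computable in polynomial time for every complete polynomial structure of step at most two (Theorem \ref{StepTwo}). It is $\PSPACE$-complete for one structure of step three (Theorem \ref{StepThree}). It is also $\PSPACE$-complete for all free Carnot groups of rank at least two and large step, as is word length in their standard lattices (Theorem \ref{Free}). In every case the space and its vector fields are fixed. The input consists only of the endpoints and the precision.

The closest earlier results concern differential equations and discrete groups. Kawamura \cite{Ka} proved that Lipschitz initial value problems can be $\PSPACE$-complete. There the computation is stored in a non-analytic vector field. Myasnikov, Roman'kov, Ushakov and Vershik \cite{MRUV} observed that word length in a fixed nilpotent group is computable in polynomial time when the input is a word. Macdonald, Myasnikov, Nikolaev and Vassileva \cite{MMNV} showed that the word, conjugacy and subgroup membership problems remain polynomial for binary coordinates. Our result shows that word length does not, unless $\mathsf P=\PSPACE$. Lohrey and Thumm \cite{LT} recently proved $\PSPACE$-completeness of word length in permutation groups of class three, where the group and its generators are part of the input.

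Several of our ingredients are familiar. Simulation of machines by piecewise constant velocities appears in \cite{AMP}. Imposing a constraint through the integral of a square is a standard device in control theory, and is the mechanism of the Martinet example \cite{Mo}. Hakavuori \cite{Ha} showed that trajectories of polynomial differential equations lift to abnormal curves in Carnot groups. What we need in addition is an exponentially accurate comparison with \emph{all} competing curves. In a group we also need a way to name the endpoint of a computation without performing it.

\subsection{Sub-Riemannian Distance}

We recall the facts that we will use, and refer to \cite{Mo} for a full account. A \emph{polynomial structure} on $\R^D$ is a family $X_1,\dots,X_r$ of pointwise independent polynomial vector fields with rational coefficients. We require that, for some $s$, their brackets of length at most $s$ span $\R^D$ at every point. The least such $s$ is the \emph{step}. A curve is \emph{horizontal} if $\dot\gamma=\sum u_iX_i(\gamma)$, and its length is $\int|u|$. The distance $d(\bx,\by)$ is the infimum of the lengths of horizontal curves from $\bx$ to $\by$.

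All our structures are assumed \emph{complete}, so closed balls are compact and the infimum is attained. By the ball--box theorem, on each compact set
\begin{align}\label{BallBox}
d(\bx,\by)\le C|\bx-\by|^{1/s}.
\end{align}
Consider the Hamiltonian
\begin{align*}
H(\bx,\bp)=\frac12\sum_i\langle\bp,X_i(\bx)\rangle^2 .
\end{align*}
Its flow exists for all time. Its trajectories project to horizontal curves of constant speed $\sqrt{2H}$. We write $\exp_\bx(\bp)$ for the position at time $1$ of the trajectory that starts at $(\bx,\bp)$. In step two, the following theorem will allow us to bound $\bp$.

\begin{theorem}[Agrachev and Lee \cite{AL}]\label{Lip}
For a complete sub-Riemannian structure of step at most two, $d^2$ is a locally Lipschitz function of its two arguments.
\end{theorem}

\subsection{Model of Computation}

Let $\Omega=[-1,1]^D$; any other fixed cube would serve equally well. To \emph{compute $d$} is to produce, from rational points $\bx,\by\in\Omega$ in binary and an integer $n$ in unary, a rational number within $2^{-n}$ of $d(\bx,\by)$. An algorithm may contain constants that depend on the structure.

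We call $d$ \emph{$\PSPACE$-hard} if there are a $\PSPACE$-complete language $\cL$ and a polynomial-time map $w\mapsto(\bx,\by,\theta,n)$, with $\theta$ rational, such that
\begin{align*}
w\in\cL\implies d(\bx,\by)\le\theta,\qquad w\notin\cL\implies d(\bx,\by)\ge\theta+2^{-n}.
\end{align*}
One evaluation of $d$ then decides whether $w\in\cL$. Every complete polynomial structure has a distance computable in polynomial space, as we show in the appendix (Theorem \ref{Space}). We therefore call a $\PSPACE$-hard distance \emph{$\PSPACE$-complete}.

\section{Construction}

\subsection{Spectral Approximation of the Distance}

We first replace the minimization over curves by a polynomial problem in $D$ variables. Fix $R>0$ and $\bx\in\Omega$. Let $E_\delta$ be a polynomial map that is within $\delta$ of $\exp_\bx$ on $[-R,R]^D$, and define
\begin{align}\label{Approx}
d_\delta(\bx,\by)=\min\left\{\sqrt{2H(\bx,\bp)}\;:\;\bp\in[-R,R]^D,\ |E_\delta(\bp)-\by|\le\delta\right\}.
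\end{align}
We will reduce $\delta$ by raising the degree of $E_\delta$, with no subdivision of the cube. This succeeds when one value of $R$ suffices for all pairs of endpoints, which we will show is the case in step two.

\subsection{Counter Machines}

For the lower bounds we need a machine whose instructions are linear. A \emph{counter machine} is a finite directed graph with state set $Q$ and edge set $\cE$. It has no loops, and at most one edge joins any two states, in either direction. A \emph{configuration} is a pair $(q,c)\in Q\times\Z^3$. An edge $e$ from $q$ to $q'$ carries a vector $a_e\in\Z^3$, and permits the move $(q,c)\to(q',c+a_e)$. Some edges with $a_e=0$ are \emph{tests} of a counter $i$, and may be used only when $c_i=0$. A \emph{run} is a finite sequence of permitted moves.

Throughout, $\cL$ is the language of true quantified Boolean formulas. It is $\PSPACE$-complete and is decidable in linear space.

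\begin{lemma}\label{Machine}
There are a counter machine with states $\qin\ne\qacc$, an integer $C_0\geq1$, and a polynomial-time map $w\mapsto c_w\in\Z^3$ with the following properties, where $B=2^{C_0(|w|+1)}$:
\begin{enumerate}
\item $|c_w|\le B$,
\item if $w\in\cL$, some run of at most $B$ moves leads from $(\qin,c_w)$ to $(\qacc,0)$,
\item if $w\notin\cL$, no run from $(\qin,c_w)$ reaches the state $\qacc$.
\end{enumerate}
\end{lemma}

This is a variant of Minsky's simulation \cite{Min}, and we give the proof in the appendix. From now on $B$ has this meaning. We write $f\lesssim g$ if $f\le B^Cg$, with $C$ independent of $w$ and of the scaling parameters $\eta$ and $K$ introduced below.

\subsection{Runs as Curves}

Let $\R^m=\R^Q\times\R^3$, with coordinates $z=(y,c)$. We identify the configuration $(q,c)$ with the point $(\mathbf 1_q,c)$, where $\mathbf 1_q$ is the unit vector of the state $q$. We write $z_w=(\mathbf 1_{\qin},c_w)$ and $\zacc=(\mathbf 1_{\qacc},0)$. To an edge $e$ from $q$ to $q'$ we assign the velocity
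\begin{align*}
v_e=(\mathbf 1_{q'}-\mathbf 1_q,\,a_e)
\end{align*}
and the affine map $\ell_e$ whose components are
\begin{align}\label{Guard}
y_p\quad(p\ne q,q'),\qquad y_q+y_{q'}-1,\qquad c_i\quad\text{(if $e$ tests the counter $i$)}.
\end{align}
A permitted move from $z$ along $e$ traces the segment $z+[0,1]v_e$, and $\ell_e$ vanishes on this segment. Thus a run is a curve that uses the velocity $v_e$ only where $\ell_e=0$.

\section{Convergence and Stability}

We now analyze the two constructions. The first result shows that (\ref{Approx}) converges geometrically with the degree in step two. The second shows that a curve which nearly obeys the rules of a machine must follow one of its runs.

\subsection{Geometric Convergence in Step Two}

\begin{lemma}\label{Covector}
For a complete polynomial structure of step at most two, there is an integer $R$ such that for all $\bx,\by\in\Omega$, some $\bp$ with $|\bp|\le R$ satisfies $\exp_\bx(\bp)=\by$ and $2H(\bx,\bp)=d(\bx,\by)^2$.
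\end{lemma}

\begin{proof}
By Theorem \ref{Lip}, $f=\frac12d(\bx,\cdot)^2$ has a Lipschitz constant $\Lambda$ on $2\Omega$ that is independent of $\bx\in\Omega$. Let $\by_j$ minimize $f+j|\cdot-\by|^2$ over $2\Omega$. Comparison with the value at $\by$ gives $j|\by_j-\by|\le\Lambda$. So $\by_j$ is an interior point for large $j$.

A constant speed minimizer from $\bx$ to $\by_j$ is then a local minimizer, with free endpoint, of
\begin{align*}
\frac12\int_0^1|u|^2+j|\gamma(1)-\by|^2 .
\end{align*}
By the maximum principle, it is the projection of a trajectory of $H$ with final covector $-\bp_j$, where $\bp_j=2j(\by_j-\by)$. Reversing time gives $\exp_{\by_j}(\bp_j)=\bx$ and $2H(\by_j,\bp_j)=d(\bx,\by_j)^2$. Since $|\bp_j|\le2\Lambda$, we may pass to a convergent subsequence. This proves the claim with $\bx$ and $\by$ interchanged.
\end{proof}

\begin{theorem}\label{StepTwo}
The distance of every complete polynomial structure of step at most two is computable in polynomial time.
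\end{theorem}

\begin{proof}
Take $R$ from Lemma \ref{Covector}. The covector supplied by that lemma is admissible in (\ref{Approx}), so $d_\delta\le d$. Conversely, an admissible $\bp$ gives a horizontal curve of length $\sqrt{2H(\bx,\bp)}$ that ends within $2\delta$ of $\by$. Applying (\ref{BallBox}), we obtain
\begin{align}\label{Sandwich}
d_\delta(\bx,\by)\le d(\bx,\by)\le d_\delta(\bx,\by)+C\sqrt\delta .
\end{align}
It therefore suffices to evaluate $d_\delta$ for $\delta=2^{-O(n)}$.

The map $(\bx,\bp)\mapsto\exp_\bx(\bp)$ is real analytic. It extends to a bounded holomorphic map on a complex neighborhood of $\Omega\times[-R,R]^D$. Hence its tensor product Chebyshev interpolant in $\bp$, of degree $\nu$ in each variable, has error $O(\rho^{-\nu})$ for some $\rho>1$, uniformly in $\bx$. Thus $\nu=O(n)$ suffices, and there are $O(n^D)$ nodes.

The trajectories involved stay in a fixed compact set up to time $1$. A fixed number of Taylor steps of order $O(n)$ therefore gives the value at each node to $O(n)$ digits in polynomial time; compare \cite{MM}. Converting these values to monomial coefficients, and then rounding, loses only $O(n)$ digits. This produces in polynomial time a map $E_\delta$ with rational coefficients.

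For rational $\theta\geq 0$, the statement $d_\delta(\bx,\by)\le\theta$ asserts that a fixed number of polynomial inequalities in $D$ real variables have a solution. For fixed $D$, this is decidable in time polynomial in the degree and the bit length \cite{Re}. Bisection in $\theta$ completes the computation.
\end{proof}

\subsection{Approximate Runs are Runs}

Our hardness proofs will show that a short curve obeys the rules of the machine up to a small integrated error. Such a curve might mix several edges, or switch between them infinitely often. The next theorem shows that it still yields a run, with an error tolerance that is polynomial in the length of the computation.

\begin{theorem}\label{Stability}
For every counter machine with a distinguished state $\qacc$ there is a constant $C_1\ge1$ with the following property. Let $z_0$ be a configuration, $M\ge1$ and $0<\delta\le(C_1M)^{-2}$. Let $z:[0,L]\to\R^m$ be continuous, and let $u_e\ge0$ be integrable functions. If:
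\begin{enumerate}
\item $\sum_e\int_0^Lu_e\le M$,
\item $\left|z(\tau)-z_0-\sum_ev_e\int_0^\tau u_e\right|\le\delta$ for all $\tau$,
\item $\sum_e\int_0^Lu_e\,|\ell_e(z)|\le\delta$,
\item $z(L)=\zacc$,
\end{enumerate}
then some run from $z_0$ reaches the state $\qacc$.
\end{theorem}

\begin{proof}
Set $u_e$ to zero wherever $|\ell_e(z)|>\sqrt\delta$. By (3), this removes total mass at most $\sqrt\delta$. With these new functions, replace $z$ by the curve $z_0+\sum_ev_e\int_0^\tau u_e$. It differs from the old curve by $O(\sqrt\delta)$. So, for $\varepsilon=C\sqrt\delta$ with $C$ depending only on the machine,
\begin{align}\label{Clean}
u_e(\tau)>0\implies|\ell_e(z(\tau))|\le\varepsilon,\qquad|z(L)-\zacc|\le\varepsilon .
\end{align}
By taking $C_1$ large we make $M\varepsilon$ as small as we wish. In particular, we assume $\varepsilon<1/12$.

Say that the curve is \emph{at $q$} when $\|y-\mathbf 1_q\|_\infty\le3\varepsilon$. Suppose that it is at $q\ne\qacc$ at time $\sigma$. Since $y_q(L)\le\varepsilon$, there is a first time $\sigma'>\sigma$ with $y_q(\sigma')=2\varepsilon$. On $[\sigma,\sigma']$ we have $y_q>\varepsilon$. By (\ref{Guard}) and (\ref{Clean}), only edges incident to $q$ can have $u_e>0$ there.

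The function $y_q$ is not constant on any interval ending at $\sigma'$. Hence some edge $e$ incident to $q$ has $u_e>0$ at times arbitrarily close to $\sigma'$. By continuity,
\begin{align}\label{Exit}
|\ell_e(z(\sigma'))|\le\varepsilon .
\end{align}
Let $q'$ be the other endpoint of $e$. It follows from (\ref{Exit}) and $y_q(\sigma')=2\varepsilon$ that the curve is at $q'$ at time $\sigma'$.

Put $F_{e'}=\int_\sigma^{\sigma'}u_{e'}\ge0$. If $e'$ joins $q$ and $p$, then $e'$ is the only edge that can change $y_p$ during $[\sigma,\sigma']$. Therefore
\begin{align*}
y_p(\sigma')-y_p(\sigma)=\pm F_{e'},
\end{align*}
with the plus sign exactly when $e'$ is directed from $q$ to $p$. For $p\ne q'$ this gives $F_{e'}\le6\varepsilon$. For $p=q'$ it shows that $e$ is directed from $q$ to $q'$, and that $|F_e-1|\le6\varepsilon$. Consequently
\begin{align}\label{Update}
c(\sigma')-c(\sigma)=a_e+O(\varepsilon).
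\end{align}

Start at time $0$ and repeat this argument. Each repetition uses mass at least $1/2$, so by (1) we arrive at $\qacc$ after at most $2M$ repetitions. We obtain a directed path $e_1,e_2,\dots$ in the graph. By (\ref{Update}), at the end of the $j$-th repetition $c$ is within $O(M\varepsilon)<1/2$ of the integer vector
\begin{align*}
c^{(j)}=c(0)+a_{e_1}+\dots+a_{e_j}.
\end{align*}
If $e_j$ tests the counter $i$, then (\ref{Exit}) forces $c^{(j)}_i=0$, and $c^{(j-1)}=c^{(j)}$. So every move is permitted, and the path is a run.
\end{proof}

\subsection{The Cost of Reversing Time}

We will enforce constraints through integrals $\int W\,dt$ with $W\ge0$, where $t$ is one of the coordinates. A horizontal curve may let $t$ decrease, and so cancel a violation. The following inequality limits this effect.

\begin{lemma}\label{Reverse}
Let $t,x$ be $1$-Lipschitz functions on $[0,L]$ with $t(0)=x(0)=0$. Put $\Delta=L-t(L)$ and $A=\max|x|$. Then $\int\dot t^-\le\Delta$, where $\dot t^-$ is the negative part of $\dot t$. For every even $N\ge2$,
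\begin{align*}
\int x^N\,dt\ge A^N\left(\frac A{N+1}-\Delta\right).
\end{align*}
In particular, $\int x^2\,dt\ge-2\Delta^3$.
\end{lemma}

\begin{proof}
The function $1-\dot t$ has integral $\Delta$ and dominates $\dot t^-\geq0$. Since $|x|$ rises from $0$ to $A$ at speed at most one, $\int x^N\,d\tau\ge A^{N+1}/(N+1)$. Subtract $\int x^N(1-\dot t)\,d\tau\le A^N\Delta$. For $N=2$ the resulting bound is smallest at $A=2\Delta$, where it equals $-\frac43\Delta^3$.
\end{proof}

\section{A Hard Structure of Step Three}

\subsection{Construction}

We use the machine of Lemma \ref{Machine}. For $z=(y,c)$ let $\mu(z)=\sum_qy_q$, so that $\mu(v_e)=0$. Let $\tilde\ell_e$ be the linear map obtained from (\ref{Guard}) by replacing the constant $1$ with $\mu(z)$. Consider the space with coordinates
\begin{align*}
(t,x,\xi,h,z,\zeta)\in\R\times\R^\cE\times\R^\cE\times\R^m\times\R^m\times\R,
\end{align*}
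and the homogeneous quartic
\begin{align*}
W=\sum_e\left(\left(x_e\,\mu(z)-\xi_e^2\right)^2+x_e^2\,|\tilde\ell_e(z)|^2\right).
\end{align*}
The vector fields of the structure are $\partial_{x_e}$, $\partial_{\xi_e}$, $\partial_{h_i}$ and
\begin{align}\label{Field}
X_0=\partial_t+\Big(h+\sum_ex_ev_e\Big)\cdot\partial_z+\left(|h|^2+W\right)\partial_\zeta .
\end{align}
Thus the length of a horizontal curve is the Euclidean length of its projection $(t,x,\xi,h)$. Since
\begin{align*}
[\partial_{h_i},X_0]=\partial_{z_i}+2h_i\partial_\zeta,\qquad[\partial_{h_i},[\partial_{h_i},X_0]]=2\partial_\zeta,
\end{align*}
the brackets of length at most three span everywhere. At the origin those of length two do not, so the step is three. On a ball, the coordinates $t,x,\xi,h$ are bounded, hence so is $z$, and hence so is $\zeta$. The structure is therefore complete.

\subsection{Hardness}

The computation will take place at a small amplitude $\eta$, close to the $t$-axis. Carrying it out adds length of order $\eta^2$. A false computation makes $\int W\dot t^+$ of order $\eta^4$, whereas reversing $t$ within the same length can cancel only an amount of order $\eta^6$.

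\begin{theorem}\label{StepThree}
The distance of the step three structure (\ref{Field}) is $\PSPACE$-complete.
\end{theorem}

\begin{proof}
Let $\eta=B^{-C_2}$, where the integer $C_2$ will be chosen last. We take the endpoints
\begin{align*}
\bx=(0,0,0,0,\eta z_w,0),\qquad\by=(1,0,0,0,\eta\zacc,0).
\end{align*}

Suppose first that $w\in\cL$, and take a run of $T\le B$ moves from $z_w$ to $\zacc$. Let $t$ increase from $0$ to $1$, with $h=0$, and divide $[0,1]$ into $T$ equal intervals. On the $j$-th interval, let $e$ be the edge of the $j$-th move and set
\begin{align*}
x_e=2\eta T\sin^2(\pi Tt),\qquad\xi_e=\eta\sqrt{2T}\,\sin(\pi Tt).
\end{align*}
All other components of $x$ and $\xi$ are zero. Then $z/\eta$ traces the run, $\mu(z)=\eta$, and $W=0$. So the curve ends at $\by$. Its length is at most
\begin{align*}
1+\frac12\int_0^1\left(|\dot x|^2+|\dot\xi|^2\right)dt\le1+\Theta\eta^2,
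\end{align*}
where $\Theta$ is a fixed integer power of $B$.

Conversely, suppose that a horizontal curve from $\bx$ to $\by$ has length $L\le1+2\Theta\eta^2\le2$. We will show that $w\in\cL$. Parametrize the curve by arclength. Then $\Delta=L-1\lesssim\eta^2$, and
\begin{align*}
\int\left(|\dot x|^2+|\dot\xi|^2+|\dot h|^2\right)=\int(1-\dot t^2)\le2\Delta .
\end{align*}
Hence $|x|,|\xi|,|h|\lesssim\eta$. It follows that $|z|\lesssim\eta$ and $W\lesssim\eta^4$.

The coordinate $\zeta$ vanishes at both ends, so $\int(|h|^2+W)\,dt=0$. We use this identity twice, together with Lemma \ref{Reverse}:
\begin{align}
\int W\dot t^+&=\int W\dot t^--\int|h|^2\,dt\le\Delta\max W+2m\Delta^3\lesssim\eta^6,\label{WBound}\\
\int|h|^2\dot t^+&\le\int\left(|h|^2+W\right)\dot t^-\lesssim\eta^4.\nonumber
\end{align}
The second bound gives $\int|h||\dot t|\lesssim\eta^2$, and so $|\mu(z)-\eta|\lesssim\eta^2$. For large $C_2$ we therefore have $\mu(z)\ge\eta/2$, and
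\begin{align}\label{Homog}
\left|\ell_e(z/\eta)-\tilde\ell_e(z)/\eta\right|\lesssim\eta .
\end{align}
By (\ref{WBound}) and the Cauchy--Schwarz inequality, $\int\sqrt W\,\dot t^+\lesssim\eta^3$. The definition of $W$ gives $x_e^-\mu(z)\le\sqrt W$ and $|x_e||\tilde\ell_e(z)|\le\sqrt W$. Thus
\begin{align}\label{Errors}
\int x_e^-\dot t^+\lesssim\eta^2,\qquad\int|x_e||\tilde\ell_e(z)|\,\dot t^+\lesssim\eta^3 .
\end{align}

We apply Theorem \ref{Stability} to the curve $z/\eta$, with $u_e=x_e^+\dot t^+/\eta$. Condition (1) holds with $M\lesssim1$. Since
\begin{align*}
\frac{\dot z}{\eta}-\sum_eu_ev_e=\frac1\eta\Big(h\dot t-\sum_e\left(x_e^-\dot t^++x_e\dot t^-\right)v_e\Big),
\end{align*}
the bounds above give condition (2) with $\delta\lesssim\eta$. Condition (3), also with $\delta\lesssim\eta$, follows from (\ref{Homog}) and (\ref{Errors}). Condition (4) holds by the choice of $\by$. For a sufficiently large fixed $C_2$ we have $\delta\le(C_1M)^{-2}$. So a run from $z_w$ reaches $\qacc$, and $w\in\cL$.

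We have shown that $d(\bx,\by)\le1+\Theta\eta^2$ if $w\in\cL$, and that $d(\bx,\by)>1+2\Theta\eta^2$ otherwise. The endpoints lie in $\Omega$. All these data have $O(|w|)$ bits and are computable in polynomial time.
\end{proof}

\section{Free Carnot Groups}

The structure (\ref{Field}) records only those integrals whose final values we know. A free Carnot group records every iterated integral up to a given order, and most of these depend on the whole course of the computation. We will show that the computation can be continued so that it ends at an element known in advance.

\subsection{Signatures}

The \emph{signature} of level $s$ of a Lipschitz path in $\R^r$ is the collection of its iterated integrals of order at most $s$. These signatures form the free Carnot group $G_{r,s}$, in which multiplication corresponds to concatenation. The distance $d(1,g)$ is the least Euclidean length of a path with signature $g$ \cite[Chapter 7]{FV}. In exponential coordinates, this is the distance of a complete polynomial structure. Dilation of paths by $\lambda>0$ multiplies it by $\lambda$.

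The signatures of the $r$ unit coordinate segments generate the free nilpotent group $\Gamma_{r,s}$. We write $|g|$ for word length in these generators, so that $d(1,g)\le|g|$. Signature, exponential and Mal'cev coordinates are related by fixed polynomial maps with rational coefficients, and any of them may be used for the input.

\subsection{Submonoids of Nilpotent Groups}

We use two known facts about a finitely generated nilpotent group. First, it satisfies a law $U(a,b)=V(a,b)$, where $U$ and $V$ are positive words beginning with different letters \cite{Ma,NT}. Second, each of its subgroups is finitely generated and at most polynomially distorted \cite{Os}. That is, word length in the subgroup is bounded by a polynomial in the ambient word length. Related absorption properties of submonoids were studied by Shafrir \cite{Sh}. We need the following quantitative form.

\begin{lemma}\label{Absorb}
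Let $S$ be a submonoid of a finitely generated nilpotent group $\Gamma$. There are $g\in S$ and $C$ such that $\sigma^{-1}g^n\in S$ whenever $\sigma\in S$ and $n\ge(2+|\sigma|)^C$.
\end{lemma}

\begin{proof}
Let $\Gamma_1$ be the group generated by $S$, with lower central series $\Gamma_1\supset\dots\supset\Gamma_{\kappa+1}=\{1\}$. Choose a finite symmetric generating set $F_i$ for each $\Gamma_i$.

By the positive law, for $a,b\in S$ there are $a',b'\in S$ with $aa'=bb'$. Hence $S^{-1}S\subset SS^{-1}$, and so $\Gamma_1=SS^{-1}$. Thus each element of $\Gamma_1$ can be moved into $S$ by right multiplication with an element of $S$, and further such multiplications keep it there. Treating the elements of $\bigcup F_i$ one at a time, we find $g\in S$ with $fg\in S$ for all $f\in\bigcup F_i$.

Let $h\in\Gamma_i$, and write $h=f_1\cdots f_j$ with letters in $F_i$ and $j$ bounded by a polynomial in $|h|$. Put
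\begin{align*}
\pi=(f_1g)\cdots(f_jg)\in S,\qquad h'=\pi^{-1}hg^j .
\end{align*}
Since $\Gamma_i/\Gamma_{i+1}$ is central in $\Gamma_1/\Gamma_{i+1}$, we have $h'\in\Gamma_{i+1}$. Moreover $|h'|=O(j)$, and
\begin{align*}
hg^n=\pi\,h'g^{n-j}.
\end{align*}
Starting from $h=\sigma^{-1}$ and applying this $\kappa$ times gives $\sigma^{-1}g^n=\pi_1\cdots\pi_\kappa\,g^{n-j_1-\dots-j_\kappa}$. Here each $\pi_i\in S$, and each $j_i$ is bounded by a polynomial in $|\sigma|$. The product lies in $S$ once $n\ge j_1+\dots+j_\kappa$.
\end{proof}

\subsection{Construction}

\subsubsection{Choice of Machine}
We enlarge the machine of Lemma \ref{Machine} by a state $q_*$ and by edges $\qacc\to q_*\to\qin$ that leave the counters unchanged. We also attach six directed triangles at $q_*$, each of which adds $1$ or $-1$ to one counter. A run from $\qin$ cannot use the new edges before it reaches $\qacc$, so Lemma \ref{Machine} remains true. For every $w$ there is now an explicit run $\rho_w$ from $\zacc$ to $z_w$. It has $O(B)$ moves, and consists of two single edges and powers of at most three triangles.

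Number the edges of this machine $1,\dots,k$, and identify each edge with its number. Set
\begin{align*}
N=16k,\qquad s_0=N+1,
\end{align*}
and fix $r\ge2$ and $s\ge s_0$.

\subsubsection{Choice of Target}
Call the first two coordinates of $\R^r$ $t$ and $x$, and let $a,b\in\Gamma_{r,s}$ be the corresponding generators. Define
\begin{align*}
\varphi(e)=b^e\,a\,b^{-e},
\end{align*}
and extend $\varphi$ multiplicatively to sequences of edges. The associated lattice path raises $x$ to the height $e$, advances $t$ by one, and returns $x$ to zero.

Let $S$ be the image under $\varphi$ of the set of runs from $\zacc$ to itself. It is a monoid that does not depend on $w$. Take $g\in S$ from Lemma \ref{Absorb}, and put
\begin{align}\label{Target}
g_w=\varphi(\rho_w)^{-1}g^n,\qquad n=B^{C_3}.
\end{align}
The element $g_w$ is computable in polynomial time by repeated squaring. Let $T$ be its $t$-coordinate, so that $|T|\lesssim1$.

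\begin{lemma}\label{Positive}
For a sufficiently large fixed integer $C_3$, the following holds. If $w\in\cL$, then $g_w$ is a product of $T$ of the elements $\varphi(e)$.
\end{lemma}

\begin{proof}
Let $\pi_w$ be a run of at most $B$ moves from $z_w$ to $\zacc$. Then $\sigma=\varphi(\rho_w)\varphi(\pi_w)$ lies in $S$, and $|\sigma|=O(B)$. By Lemma \ref{Absorb}, $\sigma^{-1}g^n\in S$ when $C_3$ is large. Hence $g_w=\varphi(\pi_w)\,\sigma^{-1}g^n$ is a product of elements $\varphi(e)$. Each factor contributes one to the $t$-coordinate.
\end{proof}

\subsubsection{Choice of Integrals}
Let $L_e$ be the Lagrange basis polynomials for the nodes $1,\dots,k$, and define
\begin{align*}
\Pi(x)=\prod_e(x-e),\qquad V(x)=\sum_eL_e(x)v_e,\qquad P(x,z)=\Pi(x)^2+\sum_eL_e(x)^2|\ell_e(z)|^2 .
\end{align*}
Along any path that starts at the origin of $\R^r$, put $z(\tau)=z_w+\int_0^\tau V(x)\,dt$.

\begin{lemma}\label{Moments}
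For every $w$, every path on $[0,L]$ with signature $g_w$ satisfies
\begin{align*}
z(L)=\zacc,\qquad\int P(x,z)\,dt=0,\qquad\left|\int x^N\,dt\right|\lesssim1 .
\end{align*}
\end{lemma}

\begin{proof}
A product of iterated integrals of orders $i$ and $j$ is a linear combination of iterated integrals of order $i+j$. Integration against $dt$ raises the order by one. So the three quantities involve orders at most $k$, $4k$ and $N+1$, and they depend only on the signature.

We may therefore evaluate them on the lattice path given by (\ref{Target}). It traverses the path of $\rho_w$ backwards, and then $n$ times the path of a fixed run from $\zacc$ to itself. Whenever $t$ changes, $x$ equals some $e$, and $z$ moves forwards or backwards along the segment of a permitted move on the edge $e$. There $P=0$. The curve $z$ retraces $\rho_w$ from $z_w$ to $\zacc$, and returns to $\zacc$ after each of the $n$ runs. Finally, $|x|\le k$ and $t$ has total variation $O(B+n)$.
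\end{proof}

\subsection{Hardness}

\begin{theorem}\label{Free}
Let $r\ge2$ and $s\ge s_0$. Then:
\begin{enumerate}
\item the distance of $G_{r,s}$ is $\PSPACE$-complete,
\item it is $\PSPACE$-complete to decide whether $|g|\le\theta$, given $g\in\Gamma_{r,s}$ by its coordinates in binary and an integer $\theta$ in binary.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $K=B^{C_4}$, where the integer $C_4$ will be chosen last. Stretching the $t$-axis by $K$ induces an automorphism of $G_{r,s}$. It sends $a$ to $a^K$ and fixes the other generators. Let $\hat g_w\in\Gamma_{r,s}$ be the image of $g_w$, and put $\Theta=2k|T|\lesssim1$. By Lemma \ref{Positive},
\begin{align}\label{Yes}
w\in\cL\implies d(1,\hat g_w)\le|\hat g_w|\le KT+\Theta .
\end{align}

Conversely, suppose that a path with signature $\hat g_w$ has length $L\le KT+\Theta+1$. Parametrize it by arclength, and write its first two coordinates as $(Kt,x)$. Then Lemma \ref{Moments} applies to $(t,x)$. Lemma \ref{Reverse} applies to $(Kt,x)$, with $\Delta=L-KT\lesssim1$. It gives
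\begin{align*}
\int\dot t^-\lesssim K^{-1},\qquad\int\dot t^+=T+\int\dot t^-\lesssim1,\qquad A^N\left(\frac A{N+1}-\Delta\right)\le K\int x^N\,dt\lesssim K,
\end{align*}
where $A=\max|x|$. Either $A\le2(N+1)\Delta$ or $A^{N+1}\lesssim K$. In both cases $A\lesssim K^{1/N}$.

Since $N=16k$, and $\Pi$, $L_e$ and $V$ have degree at most $k$, it follows that
\begin{align*}
|V(x)|\lesssim K^{1/16},\qquad|z|\lesssim K^{1/16},\qquad P(x,z)\lesssim K^{1/4}.
\end{align*}
As $\int P\,dt=0$, we have $\int P\dot t^+=\int P\dot t^-\lesssim K^{-3/4}$. Hence
\begin{align}\label{PBound}
\int\sqrt P\,\dot t^+\lesssim K^{-3/8}.
\end{align}

Let $\chi_e$ be the indicator function of the interval $|x-e|<1/2$, and put $u_e=\chi_e(x)\dot t^+$. For all real $x$ and all $z$,
\begin{align}\label{Round}
\Big|V(x)-\sum_e\chi_e(x)v_e\Big|\le C|\Pi(x)|\le C\sqrt P,\qquad\chi_e(x)|\ell_e(z)|\le2^k\sqrt P .
\end{align}
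The first inequality holds on the interval around $e$ because $V(e)=v_e$ and $|\Pi(x)|\ge2^{-k}|x-e|$ there. It holds outside these intervals because $|\Pi|\ge2^{-k}$ and $\deg V<\deg\Pi$. The last inequality holds because $|L_e|\ge2^{-k}$ where $\chi_e=1$.

We apply Theorem \ref{Stability} to the enlarged machine. Condition (1) holds with $M\lesssim1$. Conditions (2) and (3) hold with $\delta\lesssim K^{-3/8}$, by (\ref{PBound}), (\ref{Round}) and the bound $\int|V(x)|\dot t^-\lesssim K^{-15/16}$. Condition (4) is part of Lemma \ref{Moments}. For a sufficiently large fixed $C_4$ we conclude that $w\in\cL$. Therefore
\begin{align}\label{No}
w\notin\cL\implies|\hat g_w|\ge d(1,\hat g_w)\ge KT+\Theta+1 .
\end{align}

Together, (\ref{Yes}) and (\ref{No}) prove hardness in (2). Dilation by a fixed negative power of $B$ brings $\hat g_w$ into $\Omega$ and leaves a gap of $2^{-O(|w|)}$. This proves (1).

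For membership in (2), guess a word of length at most $\theta$ one letter at a time, storing only its length and the coordinates of its product. These have $O(\log(2+|\theta|))$ bits. Savitch's theorem \cite{Sa} makes the procedure deterministic in polynomial space.
\end{proof}

Both reductions use only $O(|w|)$ bits, which gives a quantitative consequence.

\begin{corollary}
Consider any of the distances in Theorems \ref{StepThree} and \ref{Free}. It is computable in polynomial time if and only if $\mathsf P=\PSPACE$. Under the exponential time hypothesis, it cannot be computed in time $2^{o(n/\log n)}$, where $n$ bounds both the number of digits requested and the length of the endpoints.
\end{corollary}

\begin{proof}
The first statement follows from completeness and the bisection in the proof of Theorem \ref{Space}. For the second, a 3-SAT instance with $j$ clauses is a quantified formula of length $O(j\log j)$. The proposed algorithm would decide it in time $2^{o(j)}$, which contradicts the hypothesis by \cite{IPZ}.
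\end{proof}

\section{Conclusions and Future Work}

We have shown that the step separates easy from hard sub-Riemannian distances. In step two, covectors can be chosen in a fixed compact set, and polynomial approximation yields $n$ digits in polynomial time. In step three, a single polynomial structure has a $\PSPACE$-complete distance. Neither symmetry nor low rank removes the difficulty, since it persists in free Carnot groups of rank two. For these examples, the exponential time hypothesis rules out any method of cost polynomial in $\log(1/\varepsilon)$.

\subsection{Future Work}

\subsubsection{Carnot Groups of Small Step}
The step three example is not a Lie group, and we have not tried to make $s_0$ small. For free Carnot groups, our results leave the steps $3\le s<s_0$ undecided.

\subsubsection{Low Dimensions}
The dimension of our examples depends on the size of the machine in Lemma \ref{Machine}. We do not know whether a polynomial structure on $\R^3$ can have a hard distance.

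\subsubsection{Typical Endpoints}
The hard endpoints lie very close to a straight line, and form a thin set. It would be useful to know whether typical endpoints admit a polynomial-time algorithm in every step.

\section{Appendix}

We supply the two proofs that were postponed above.

\begin{proof}[Proof of Lemma \ref{Machine}]
Take a deterministic one-tape Turing machine that decides $\cL$ in linear space and erases its tape before accepting. It halts within $2^{O(|w|)}$ steps. Let its symbols be $0,\dots,\beta-1$, with $0$ as the blank. Keep its state and the scanned symbol in the state of the counter machine. Store the tape to the left and right of the head in $c_1$ and $c_2$, in base $\beta$, with the nearest cell as the least significant digit. Between simulated steps, $c_3=0$. This defines $c_w$.

An \emph{$(\alpha,\alpha')$-transfer} from counter $i$ to counter $j$, for positive integers $\alpha,\alpha'$, consists of a loop and an exit edge. The loop subtracts $\alpha$ from $c_i$ and adds $\alpha'$ to $c_j$. The exit edge tests $c_i$. If the transfer is entered with $c_i=\nu$ and $c_j=0$, it can be left exactly when $\nu$ is a nonnegative multiple of $\alpha$. In that case it is left with $c_i=0$ and $c_j=\alpha'\nu/\alpha$.

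To push a digit onto $c_i$, make a $(1,\beta)$-transfer to $c_3$ and a $(1,1)$-transfer back, and then add the digit. To pop a digit, guess it and subtract it, and then make a $(\beta,1)$-transfer to $c_3$ and a $(1,1)$-transfer back. Only the correct guess allows the first of these transfers to be left.

A step of the Turing machine is one push and one pop. Every run that completes the step therefore simulates it correctly, and some run does so in $2^{O(|w|)}$ moves. Join the accepting states to $\qacc$. Finally, replace each edge by a directed path of three edges, the first of which carries its instruction. This removes loops and multiple edges.
\end{proof}

\begin{theorem}\label{Space}
The distance of every complete polynomial structure is computable in polynomial space.
\end{theorem}

\begin{proof}
Let $R_0$ be an integer that bounds $d$ on $\Omega\times\Omega$. Horizontal curves of length at most $R_0$ that start in $\Omega$ remain in a fixed compact set. Parametrize such a curve on $[0,1]$, with $|u|\le\theta\le R_0$. On an interval of length $h=2^{-j}$,
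\begin{align*}
\gamma(\tau+h)=\gamma(\tau)+h\sum_i\bar u_iX_i(\gamma(\tau))+O(h^2),
\end{align*}
where $\bar u$ is the average of $u$ on the interval. Round the components of $\bar u$ towards zero to multiples of $h$, and round positions to multiples of $h^2$. By the discrete Gronwall inequality, the resulting Euler scheme ends within $Ch$ of $\gamma(1)$. The same bound compares any such scheme with the horizontal curve driven by its piecewise constant control.

Consider the nondeterministic procedure that guesses $1/h$ rounded controls of norm at most $\theta$, one after another. It runs the Euler scheme from $\bx$, and accepts if it ends within $Ch$ of $\by$. It uses space polynomial in $j$ and the input length. If $d(\bx,\by)\le\theta$, it can accept. If it can accept, then $d(\bx,\by)\le\theta+C'h^{1/s}$ by (\ref{BallBox}). By Savitch's theorem, acceptance is decidable in polynomial space. Taking $j=sn+O(1)$ and bisecting in $\theta$ gives $n$ digits of the distance.
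\end{proof}

\end{document}
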